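# Blow-up for the σ_k-Yamabe problem for every k

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge2$ we show that compactness fails for the $\sigma_k$-Yamabe problem in all dimensions $n\ge n(k)$. The number $n(k)$ is explicit, with $n(3)=27$ and $n(k)=2k+9$ for $k\ge27$. Compactness is known to hold for $n\le 2k$. Counterexamples were known only in the variational cases $k=1,2$. Our examples exist on every closed manifold that carries an admissible metric. A single smooth conformal class contains solutions with any number of bubbles, so even the volume bound fails. The same holds for a large class of fully nonlinear Yamabe problems.

## 1. Introduction

Let $(M^n,g)$ be a closed connected Riemannian manifold with Schouten tensor
$$A_g=\frac1{n-2}\Big(\mathrm{Ric}_g-\frac{R_g}{2(n-1)}g\Big).$$
The Schouten tensor and Schouten endomorphism of $e^{-2w}g$ are
$$A[w]=A_g+\nabla^2w+dw\otimes dw-\tfrac12|dw|^2g,\qquad E[w]=e^{2w}g^{-1}A[w].$$

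Let $\Gamma\subset\mathbb R^n$ be an open convex symmetric cone that contains the positive cone and lies in $\{\sum\lambda_i>0\}$. Let $f\in C^\infty(\Gamma)\cap C(\overline\Gamma)$ be symmetric, concave and homogeneous of degree one, with $f>0$ and $\partial_if>0$ in $\Gamma$, and $f=0$ on $\partial\Gamma$. We apply $f$ and $\Gamma$ to self-adjoint endomorphisms through their eigenvalues, and we normalize $f(\frac12I)=1$. The fully nonlinear Yamabe equation is
$$f(E[w])=1,\qquad E[w]\in\Gamma\quad\text{on }M. \tag{1.1}$$
We call $w$, and the metric $e^{-2w}g$, *admissible* if $E[w]\in\Gamma$ everywhere. The $\sigma_k$-Yamabe problem is the case $f=\mathrm{const}\cdot\sigma_k^{1/k}$, $\Gamma=\Gamma_k=\{\sigma_1,\dots,\sigma_k>0\}$.

The compactness problem [LN1, Problem 1.2] asks whether the solutions of (1.1) satisfy uniform a priori bounds whenever $g$ is admissible and $(M,g)$ is not conformal to the round sphere.

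### Known results

- Compactness holds for locally conformally flat manifolds (Li–Li [LL]).
- It holds for $(n,k)=(4,2)$ (Chang–Gursky–Yang [CGY]), for $k>n/2$ (Gursky–Viaclovsky [GV]) and for $k\ge n/2$ (Li–Nguyen [LN1]).
- For $k=1$ it holds if $n\le24$, given the positive mass theorem (Khuri–Marques–Schoen [KMS]). It fails if $n\ge25$ (Brendle [B], Brendle–Marques [BM]), and then even the volumes can be unbounded (Gong–Li [GL]).
- For $k=2$ and $n\ge27$, Deng–Lu–Wei [DLW] recently constructed an antipodally symmetric metric on $\mathbb S^n$ with a blowing-up sequence of symmetric two-bubble solutions.

These counterexamples rely on a variational structure. For $k\ge3$ the $\sigma_k$-curvature is variational only in the locally conformally flat case [BG]. To our knowledge, no counterexample was known for any $k\ge3$.

### New results

Define $n(k)$ by the following table.

| $k$ | 2, 3 | 4 | 5, 6 | 7 | 8 | 9–11 | 12–25 | 26 | $\ge27$ |
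|---|---|---|---|---|---|---|---|---|---|
| $n(k)$ | 27 | 28 | 29 | 31 | 33 | 35 | $2k+13$ | 63 | $2k+9$ |

**Theorem 1.** *Consider the $\sigma_k$-Yamabe problem with $k\ge2$ and $n\ge n(k)$. Let $M^n$ be any closed connected manifold with an admissible metric $\bar g$. Then $M$ has a smooth admissible metric $g$, not locally conformally flat, with the following property. For every integer $L\ge1$ there are smooth solutions $w_j$ of (1.1) with*
$$\min_M w_j\to-\infty,\qquad \mathrm{Vol}(M,e^{-2w_j}g)\to L\,|\mathbb S^n|.$$
*The metric $g$ can be chosen equal to $\bar g$ outside a prescribed ball and arbitrarily $C^1$-close to $\bar g$. If $\bar g$ is conformally flat in that ball, $g$ can be chosen arbitrarily $C^\infty$-close to $\bar g$.*

Thus in each dimension $n\ge63$, compactness fails for $k\le(n-9)/2$ and holds for $k\ge n/2$. Only four values of $k$ remain. We do not claim that $n(k)$ is optimal. For $k=2$ the dimension is that of [DLW], but the manifold and the number of bubbles are now arbitrary and no symmetry is needed.

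For a general cone, let $\mu$ be the number with $(-\mu,1,\dots,1)\in\partial\Gamma$, as in [LN1]. Put
$$n_\Gamma=n\,\frac{\mu-1}{\mu+1}.$$
For $\Gamma_k$ one has $\mu=(n-k)/k$ and $n_\Gamma=n-2k$.

**Theorem 2.** *The conclusion of Theorem 1 holds for every pair $(f,\Gamma)$ in each of these cases:*

- *$n\ge30$ and $n_\Gamma>16$;*
- *$n\ge36$ and $n_\Gamma>12$;*
- *$n\ge66$ and $n_\Gamma>8$.*

Both theorems follow from one algebraic criterion. Write $\mathring Y$ for the trace-free part of $Y$. By symmetry, homogeneity and concavity there is $\tau\ge0$ such that
$$f(\tfrac12I+Y)=1+\tfrac2n\big(\operatorname{tr}Y-\tau|\mathring Y|^2\big)+O(|Y|^3). \tag{1.2}$$
For $\sigma_k$, expanding about a multiple of $I$ and using $\sigma_2(\mathring Y)=-\frac12|\mathring Y|^2$ gives $\tau=\frac{k-1}{n-1}$. Put
$$N=\frac n2,\qquad \theta=\frac{2(n-1)\tau}{(n-2)^2},\qquad m_l=(l+2)\prod_{i=1}^l\frac{N+i}{N-3-i}.$$
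For a real polynomial $q(s)=\sum q_js^j$ define
$$b_j=(j+2)(N-j-1)q_j-(j+1)(N+j+2)q_{j+1},$$
$$P_1(q)=\sum_{i,j}\big[(i+1)(j+1)+N\big]m_{i+j}\,q_iq_j,\qquad P_2(q)=\sum_{i,j}m_{i+j+1}\,b_ib_j, \tag{1.3}$$
and $P=P_1+\theta P_2$.

**Theorem 3.** *Let $n\ge20$, $m\ge1$ and $d=2m+2$, and assume $2d<\min\{n-4,\,n_\Gamma\}$. If $P(q)<0$ for some $q$ of degree at most $m$, then the conclusion of Theorem 1 holds for $(f,\Gamma)$.*

### Method

We start from the construction of Wei and Zhao [WZ] for the $Q$-curvature equation. Following [B, BM], they perturb the flat metric by a polynomial multiple of a quadratic Weyl-type tensor. They then carry out the finite-dimensional reduction in a weighted supremum norm, so that a pointwise constraint survives. Their constraint is positivity; ours is admissibility.

Equation (1.1) degenerates away from the bubbles, and there we do not linearize it. We replace the ball of a weighted norm by the set of functions between two nonlinear barriers. We replace the contraction argument by Leray–Schauder degree, and the reduced energy by a reduced vector field. One of the barriers is modelled on the singular admissible metrics of Li–Nguyen [LN2].

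## 2. Preliminaries

Put $\mathcal F[w]=\frac n2\log f(E[w])$ where $E[w]\in\Gamma$, and $\mathcal F[w]=-\infty$ elsewhere. Equation (1.1) reads $\mathcal F[w]=0$. For constants $a$ we have $\mathcal F[w+a]=\mathcal F[w]+na$.

The matrices with eigenvalues in $\overline\Gamma$ form a convex cone on which $f$ is concave and monotone [CNS]. Write $Y\succeq Y'$ if $Y-Y'\in\overline\Gamma$, and use the same notation for symmetric 2-tensors. Then
$$f(Y)\le\tfrac2n\operatorname{tr}Y\ \text{ on }\Gamma,\qquad Y\succeq aI,\ a>0\ \Longrightarrow\ Y\in\Gamma,\ f(Y)\ge2a. \tag{2.1}$$
We often use the following *comparison*: if $w_1\le w_2$ near a point, with equality at that point, then $\mathcal F[w_1]\le\mathcal F[w_2]$ there.

Besides standard elliptic theory we use two published results.

**Chen's estimate** [C, Theorem 1(a)]. Let $w\in C^4$ be an admissible solution of $f(g^{-1}A[w])=\Phi(x,w)>0$. Then $|\nabla w|^2+|\nabla^2w|\le C$. The constant depends only on $C^4$ bounds for the metric and on bounds for $\Phi$ and its partial derivatives of order at most two along the graph of $w$.

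If $\Phi$ is also bounded below by a positive constant, the eigenvalues stay in a compact subset of $\Gamma$. The Evans–Krylov and Schauder estimates then apply.

**Savin's theorem** [S]. Let $F(D^2u,Du,u,x)$ be continuous and nondecreasing in $D^2u$, with $F(0,0,0,x)=0$. Suppose that $F$ is uniformly elliptic and bounded in $C^2$ where its first three arguments have norm at most $\delta_0$. Then there is $c>0$, depending only on these data, such that every solution of $F=0$ in $B_1$ with $|u|\le c$ satisfies $\|u\|_{C^{2,1/2}(B_{1/2})}\le\delta_0$.

Throughout, $\kappa=n^2$.

**Lemma 2.1.** *Suppose that $e^{-2\hat w}g$ is admissible for some smooth $\hat w$. For each $\Psi\in C^3(M)$ the equation $\mathcal F[w]-\kappa w=\Psi$ has a unique admissible solution $w=S_g(\Psi)$. It is bounded in $C^{4,1/2}$ when $\Psi$ is bounded in $C^3$ and the metric ranges over a small $C^\infty$-neighborhood of $g$. Hence $S_g:C^3\to C^3$ is compact, and it is jointly continuous in $(g,\Psi)$.*

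*Proof.* Since $\kappa>n$, comparison at the extrema of $w-\hat w$ bounds $w$ in $C^0$. Comparison at the extrema of a difference of solutions gives uniqueness. The equation is
$$f(g^{-1}A[w])=\exp\big(\tfrac2n(\Psi+(\kappa-n)w)\big),$$
so the estimates above give the $C^{4,1/2}$ bound. The linearization of $\mathcal F-\kappa$ is elliptic with zeroth-order coefficient $n-\kappa<0$, so it is invertible. The continuity method, started at $\Psi=\mathcal F[\hat w]-\kappa\hat w$, gives existence. Continuity follows from the bound and uniqueness. ∎

If $w$ is admissible, $e^{-2w}g$ has positive scalar curvature. So $U=e^{-(n-2)w/2}$ satisfies $\Delta_gU\le CU$. The weak Harnack inequality gives $\min_MU\ge c\int_MU$. Hence for each nonempty open set $\Omega$,
$$\max_Mw\le\sup_\Omega w+C_\Omega\qquad\text{for all admissible }w. \tag{2.2}$$
The constant is locally uniform in $g$.

## 3. The reduced vector field

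Sections 3–6 assume the hypotheses of Theorem 3.

### 3.1. Definition

Let $a_{ij}=1$ if $i-j\equiv\pm1\pmod n$, let $a_{ij}=-1$ if $i-j\equiv\pm2\pmod n$, and let $a_{ij}=0$ otherwise. For $y\in\mathbb R^n$ and $\deg q\le m$, put $s=|y|^2$ and
$$H_{ij}(y)=\delta_{ij}\sum_la_{il}y_l^2-a_{ij}y_iy_j,\qquad h(y)=q(s)H(y).$$
The entries of $H$ are harmonic, and (summing over repeated indices)
$$\operatorname{tr}h=0,\qquad \partial_ih_{ij}=0,\qquad h_{ij}y_j=0. \tag{3.1}$$
The tensor $h$ is invariant under the group $\mathcal G$ generated by sign changes and cyclic permutations of the coordinates.

For $p=(\xi,\lambda)$ near $p_0=(0,1)\in\mathbb R^n\times\mathbb R$, put
$$v=\frac{\lambda^2+|y-\xi|^2}{2\lambda},\qquad g_p=v^{-2}|dy|^2,\qquad \rho=\frac{\lambda}{\sqrt{\lambda^2+|y-\xi|^2}}.$$
Then $g_p$ is the unit round metric on $\mathbb S^n=\mathbb R^n\cup\{\infty\}$, and $\rho=\sin(\frac12\operatorname{dist}(\cdot,\infty))$. Unless stated otherwise, $\nabla$, $\Delta$ and integrals refer to $g_p$. The first spherical harmonics are
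$$Z_0=1-2\rho^2,\qquad Z_a=(y_a-\xi_a)/v\quad(1\le a\le n).$$
Let $\Pi$ be the $L^2$ projection onto $\mathcal H=\operatorname{span}\{1,Z_0,\dots,Z_n\}$, and let $\Pi_0$ denote the mean value.

Regard $h$ as a field of endomorphisms. Then
$$|\nabla^jh|\le C_j\rho^{-d-j}. \tag{3.2}$$
In particular $h\in W^{2,2}(\mathbb S^n)$, because $2(d+2)<n$.

Write $|\phi|_2=|\phi|+|\nabla\phi|+|\nabla^2\phi|$. For the metric $e^{-2\phi}g_p(e^{th}\cdot,\cdot)$, Taylor expansion gives
$$\mathcal F=(\Delta+n)\phi+tT_p+\mathcal Q(th,\phi)+O\big((t\rho^{-d-2}+|\phi|_2)^3\big) \tag{3.3}$$
wherever $t\rho^{-d-2}+|\phi|_2$ is small. Here $\mathcal Q$ is a universal quadratic form in the covariant 2-jets of its arguments. By (1.2) and the first variation of scalar curvature,
$$T_p=\tfrac1{2(n-1)}\operatorname{div}\operatorname{div}h.$$
Elements of $\mathcal H$ have Hessians proportional to $g_p$, and $h$ is trace-free. Hence $\Pi T_p=0$.

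Let $\varphi_p\in W^{2,2}$ be the solution of
$$(\Delta+n)\varphi_p=-T_p,\qquad\Pi\varphi_p=0.$$
The *reduced vector field* is
$$V_a(p)=-\int Z_a\,\mathcal Q(h,\varphi_p),\qquad 0\le a\le n.$$
After an affine change of variables, $V(p)$ is a fixed quadratic expression in the coefficients of the polynomial $h(\xi+\lambda y)$. So $V$ is smooth.

**Proposition 3.1.** *There is $q$ with $\deg q\le m$ and $q(0)\neq0$ such that $V(p_0)=0$ and the differential of $V$ at $p_0$ is invertible.*

### 3.2. Computation

In this subsection norms are Euclidean, $\Delta_0$ is the flat Laplacian, and $D=y\cdot\partial$ acts on matrix entries. Take $\lambda=1$ and $g=e^{th}$. By (3.1) we have $\det g=1$, $g^{-1}y=y$ and
$$\mathrm{Ric}_g=-\tfrac t2\Delta_0h+O(t^2),\qquad R_g=-\tfrac{t^2}4|\partial h|^2+O(t^3);$$
see [WZ, §4]. The Schouten endomorphism of $v^{-2}g$ is
$$v\,g^{-1}\nabla_g^2v-\tfrac12|dv|_g^2\,I+v^2g^{-1}A_g=\tfrac12I+tE'+t^2E''+O(t^3).$$
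Put $(C_\xi)_{ij}=\xi_l(\partial_ih_{jl}+\partial_jh_{il}-\partial_lh_{ij})$. By (3.1), $C_y=-(D+2)h$. Since $\partial v=y-\xi$, we find
$$E'=\frac v2(Dh+C_\xi)-\frac{v^2}{2(n-2)}\Delta_0h+\frac12h(\xi,\xi)I,$$
$$\operatorname{tr}E''=-\frac{v^2}{8(n-1)}|\partial h|^2-\frac v2\,\xi_j\partial_i(h^2)_{ij}-\frac n4|h\xi|^2.$$
Thus $T_p=\operatorname{tr}E'=\frac n2h(\xi,\xi)$, and so $\|\varphi_p\|_{W^{2,2}}=O(|\xi|^2)$. By (1.2),
$$\mathcal Q(h,0)=\operatorname{tr}E''-\tau|\mathring E'|^2-\tfrac1nT_p^2 .$$
Therefore
$$V_a(\xi,1)=\int Z_a\Big[\frac{v^2|\partial h|^2}{8(n-1)}+\frac v2\,\xi_j\partial_i(h^2)_{ij}+\tau|E'|^2\Big]v^{-n}dy+O(|\xi|^2). \tag{3.4}$$

**The dilation component.** Let $\xi=0$, so that $v=(1+s)/2$. We have $\Delta_0(s^jH)=4j(N+j+1)s^{j-1}H$. This gives
$$E'=\frac{v}{n-2}\Big(\sum_jb_js^j\Big)H.$$
The entries of $H$ are harmonic quadratics. So on each sphere centered at $0$,
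$$\langle\partial(s^iH),\partial(s^jH)\rangle\quad\text{has the same mean as}\quad 4\big[(i+1)(j+1)+N\big]s^{i+j-1}|H|^2. \tag{3.5}$$
For $0\le l\le d-1$, the integral
$$\int_0^\infty(s-1)s^{N+l}(1+s)^{1-n}ds=\mathrm B(N+l+2,N-l-3)-\mathrm B(N+l+1,N-l-2)$$
equals $m_l$ times a positive constant independent of $l$. Inserting these facts into (3.4) gives $V_0(0,1)=c_*P(q)$, where $c_*>0$ depends only on $n$. By scaling,
$$V_0(0,\lambda)=c_*\lambda^4P\big(q(\lambda^2\,\cdot)\big). \tag{3.6}$$

**The translation components.** Put $V'=(V_1,\dots,V_n)$. Since $-I\in\mathcal G$, we have $V'(0,\lambda)=0$ and $\partial_\xi V_0(0,\lambda)=0$. The matrix $\partial_\xi V'(p_0)$ commutes with $\mathcal G$, so it is scalar. Its trace is a quadratic form $J(q)$. We claim that
$$J(q)=\frac1{8(n-1)}\int v^{1-n}D|\partial h|^2\,dy-\frac12\int v^{-n}|h|^2dy+2\tau\int v^{-n-1}\langle E',\widetilde E\rangle\,dy, \tag{3.7}$$
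where
$$\widetilde E=\frac v2(D+1)(D-2)h-\frac{v^2}{2(n-2)}\Delta_0(D-2)h.$$

To see this, differentiate (3.4). In its first and third terms we may replace $\partial_{\xi_a}$ by $\partial_{\xi_a}+\partial_{y_a}$ under the integral. This operator annihilates $v$ and $Z_a$. At $\xi=0$ we have $\sum_ay_a(\partial_{\xi_a}+\partial_{y_a})E'=\widetilde E$, because $C_y=-(D+2)h$. In the second term of (3.4) we use $y_j\partial_i(h^2)_{ij}=-|h|^2$. This proves (3.7).

Let $I_0=\int|H|^2v^{1-n}dy$. Let $\langle\cdot\rangle$ denote the mean with respect to $s^{N+1}(1+s)^{1-n}ds$. Beta integrals give
$$\langle s\rangle=\frac{N+2}{N-4},\quad\langle s^{-1}\rangle=\frac{N-3}{N+1},\quad\langle v^{-1}\rangle=\frac{2(N-3)}{n-1},\quad\langle sv^{-1}\rangle=\frac{2(N+2)}{n-1}.$$
For $q=1$ we have $E'=vH$ and $\widetilde E=0$. For $q=s$ we have $\widetilde E=v\big[5s-\frac{N+2}{N-1}(1+s)\big]H$. By (3.5) and (3.7), the bilinear form of $J$ satisfies
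$$\frac{J(1,1)}{I_0}=\frac{N+1}{n-1}\langle s^{-1}\rangle-\frac12\langle v^{-1}\rangle=0, \tag{3.8}$$
$$\frac{J(1,s)}{I_0}=\frac{2(N+2)}{n-1}-\frac{N+2}{n-1}+\frac{3\tau(N+2)}{N-4}>0. \tag{3.9}$$

*Proof of Proposition 3.1.* Clearly $P(1)>0$. Also $P(s)>0$, because
$$P_2(s)=(N+2)^2m_1-6(N^2-4)m_2+9(N-2)^2m_3,$$
and $m_3>m_2$ and $N\ge10$.

Take a polynomial on which $P$ is negative. After a small perturbation its linear coefficient $q_1$ is nonzero. Let $r$ be this polynomial with its constant term removed, and put $r_\lambda(s)=r(\lambda^2s)$. For $\lambda$ near $1$, the quadratic $a\mapsto P(a+r_\lambda)$ has two simple real roots $a_\pm(\lambda)$. They are analytic in $\lambda$.

Neither root is constant. Otherwise the polynomial $\lambda\mapsto P(a+r_\lambda)$ would vanish identically for some $a$. Its constant term would force $a=0$, and its $\lambda^4$ coefficient would then be $q_1^2P(s)\ne0$.

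By (3.9), the polynomial $\lambda\mapsto J(1,r_\lambda)$ is not identically zero. So we can fix $\lambda$ near $1$ such that $a_\pm(\lambda)$, $a_\pm'(\lambda)$ and $J(1,r_\lambda)$ are all nonzero. By (3.8), the function $a\mapsto J(a+r_\lambda)$ is affine and nonconstant. It is therefore nonzero at one of the two roots, say $a$.

Put $q=a+r_\lambda$. Then $q(0)\neq0$, $P(q)=0$ and $J(q)\ne0$. The root is simple and has nonzero derivative in $\lambda$, so (3.6) gives $\partial_\lambda V_0(p_0)\ne0$. ∎

Fix this $q$. Fix a small open ball $\mathcal P$ about $p_0$ such that $p_0$ is the only zero of $V$ in $\overline{\mathcal P}$. Finally fix $z_0$ with
$$nz_0>\max_{p\in\overline{\mathcal P}}|\Pi_0\mathcal Q(h,\varphi_p)|. \tag{3.10}$$

## 4. Barriers

This section and the next prove the following statement.

**Proposition 4.1.** *Let $g_0$ be flat on a nonempty open set $U\subset M$, and let $e^{-2\hat w}g_0$ be admissible. Let $L,j\ge1$ be integers. There are metrics $g$ arbitrarily $C^\infty$-close to $g_0$, with $g-g_0$ compactly supported in $U$, such that:*

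1. *the Weyl tensor of $g$ is nonzero somewhere in $U$;*
2. *for every metric $g'$ in some $C^\infty$-neighborhood of $g$, equation (1.1) for $g'$ has a smooth solution with*
$$\min w<-j,\qquad\big|\mathrm{Vol}(e^{-2w}g')-L|\mathbb S^n|\big|<1/j.$$

### 4.1. Set-up

Since $2d<n_\Gamma$ and $2d<n-4$, we can choose $\beta$ with
$$0<\beta<\min\{d,\mu-1\},\qquad\frac\beta{\beta+2}>\frac dN .$$
Then choose $\delta>0$ small and $\nu$ close to $N-2$ such that
$$d+\delta<\nu<N-2,\qquad \beta>\frac{d+\delta}N(\beta+N-\nu).$$
For small $\varepsilon>0$ put $t=\varepsilon^{d+\delta}$ and $\rho_1=t^{1/N}$. As $\varepsilon\to0$,
$$\varepsilon=o(\rho_1),\quad t\rho_1^{-\nu-2}=o(1),\quad\rho_1^{\,n-2-\nu}=o(t),\quad(\varepsilon/\rho_1)^\beta=o(t\rho_1^{-\nu}),\quad t=o(\varepsilon^\beta). \tag{4.1}$$

After multiplying $g_0$ by a constant, we may assume that $U$ contains $L$ disjoint Euclidean balls $\{|x|<3\}$. Let $\eta:[0,\infty)\to[0,1]$ be smooth, with $\eta=1$ on $[0,\frac32]$ and $\eta=0$ on $[2,\infty)$. Define
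$$g=\exp\big(t\,\eta(|x|)\,h(x/\varepsilon)\big)$$
in each ball, and $g=g_0$ elsewhere.

The tensor $th(x/\varepsilon)$ is $\varepsilon^\delta$ times a polynomial with bounded coefficients. So $g\to g_0$ in $C^\infty$. By (3.1), the coordinates $x$ are normal coordinates and the Ricci tensor vanishes at $x=0$. The curvature tensor does not vanish there, since $q(0)\ne0$. This proves assertion 1.

Each ball has its own parameter $p=(\xi,\lambda)\in\overline{\mathcal P}$. We suppress the index of the ball. In each ball we use the objects of Section 3 with $y=x/\varepsilon$. Let $\mathcal B$ be the union of the $L$ closed unit balls. Conditions on $\rho$ describe subsets of $\mathcal B$. Put
$$\zeta=\sqrt{\varepsilon^2\lambda^2+|x-\varepsilon\xi|^2}=\frac{\varepsilon\lambda}\rho,\qquad w_p=\eta(|x|)\log\frac{\zeta^2}{2\lambda}-\log\varepsilon,$$
and set $w_p=-\log\varepsilon$ outside the balls. On $\mathcal B$,
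$$g_*:=e^{-2w_p}g=g_p(e^{th}\cdot,\cdot)=4\rho^2\zeta^{-2}g .$$
So (3.3) is an expansion of $\mathcal F[w_p+\phi]$. On all of $\mathcal B$ we have $t\rho^{-d}\le C\varepsilon^\delta\zeta^d=o(1)$. By (3.2), it follows that
$$|E[w_p]-\tfrac12I|\le Ct\rho^{-d-2}\qquad\text{on }\mathcal B. \tag{4.2}$$

### 4.2. The two barriers

With constants $K\ge1$ and $\Lambda$ to be chosen, put
$$\omega=Kt\rho^{-\nu}\ \text{ on }\mathcal B,\qquad \psi=\frac2\beta\log\big(1+e^{\beta(w_p-w_1)/2}\big)\ \text{ on }M,$$
where $w_1=\hat w-\log\varepsilon-\Lambda$. Below, $c$ and $C$ denote positive constants independent of $\varepsilon$, $K$ and the parameters.

**Lemma 4.2.** *There are positive constants $\Lambda,c_0,\rho_*,K_0$ such that, for each $K\ge K_0$ and all sufficiently small $\varepsilon$:*

(a) $\mathcal F[w_p+\omega]\le(\kappa-c_0\rho^{-2})\,\omega$ *on* $\mathcal B$;

(b) $\mathcal F[w_p-\omega]\ge(c_0\rho^{-2}-\kappa)\,\omega$ *on* $\{\rho\ge\rho_1\}$;

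(c) $\mathcal F[w_p-\psi]\ge c\,\varepsilon^\beta$ *on* $M\setminus\{\rho>\rho_*\}$.

*Proof.* On the round sphere,
$$\Delta\rho^{-\nu}=-\frac{\nu(n-2-\nu)}4\rho^{-\nu-2}+\frac{\nu(2n-2-\nu)}4\rho^{-\nu}.$$
With $c_0=\nu(n-2-\nu)/8$ this gives
$$(\Delta+n)\omega\le(\kappa-2c_0\rho^{-2})\omega.$$

For (b), apply (3.3) with $\phi=-\omega$. On $\{\rho\ge\rho_1\}$ the nonlinear terms are $o(1)\,\omega\rho^{-2}$ by (4.1). Also $t|T_p|\le CK^{-1}\omega\rho^{-2}$. This proves (b) for large $K$.

For (a), we may assume that $E[w_p+\omega]\in\Gamma$ at the point considered. We have
$$\operatorname{tr}E[w_p+\omega]=e^{2\omega}\Big(\operatorname{tr}E[w_p]+\Delta_{g_*}\omega-\tfrac{n-2}2|d\omega|_{g_*}^2\Big).$$
By (2.1), (3.2), (4.2) and $\log a\le a-1$,
$$\mathcal F[w_p+\omega]\le n\omega+\Delta_{g_*}\omega+Ct\rho^{-d-2}\le(\Delta+n)\omega+C(\varepsilon^\delta+K^{-1})\omega\rho^{-2}.$$
This proves (a). It does not require $\omega$ to be small.

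For (c), put $w_2=w_p-\psi$. Then $e^{-\beta w_2/2}=e^{-\beta w_1/2}+e^{-\beta w_p/2}$. Let
$$\alpha=e^{\beta(w_2-w_1)/2}=1-e^{-\beta\psi/2},\qquad X=d(w_1-w_p).$$
We have $dw_2=\alpha\,dw_1+(1-\alpha)dw_p$ and $d\alpha=-\frac\beta2\alpha(1-\alpha)X$. These give the exact identity
$$A[w_2]=\alpha A[w_1]+(1-\alpha)A[w_p]+\tfrac12\alpha(1-\alpha)\big(|X|_g^2\,g-(\beta+2)X\otimes X\big). \tag{4.3}$$
The tensor in the last parentheses has eigenvalues $|X|_g^2(-\beta-1,1,\dots,1)$. Since $\beta+1<\mu$, it is $\succeq c|X|_g^2g$. Also $A[w_1]=A[\hat w]\succeq cg$.

Outside $\mathcal B$, the function $w_p+\log\varepsilon$ is bounded in $C^2$, and $1-\alpha\le Ce^{-\beta\Lambda/2}$ with $C$ independent of $\Lambda$. Fix $\Lambda$ so large that (4.3) gives $A[w_2]\succeq cg$ there. Then $f(E[w_2])\ge c\varepsilon^{-2}$ outside $\mathcal B$.

With $\Lambda$ fixed, we have $\psi\le C$ and $1-\alpha\ge c$ on $M$. On $\mathcal B$,
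$$c\zeta^\beta\le\alpha\le C\zeta^\beta,\qquad c\zeta^\beta\le\psi\le C\zeta^\beta. \tag{4.4}$$
Where $\rho\le\frac12$ we have $|dw_p|_g\ge c/\zeta$, and hence $1+|X|_g^2\ge c\zeta^{-2}$. Since $\zeta^{-2}g=\frac14\rho^{-2}g_*$, (4.2) and (4.3) give
$$A[w_2]\succeq\Big(\frac{1-\alpha}2+c\zeta^\beta\rho^{-2}-Ct\rho^{-d-2}\Big)g_* .$$
The last term is absorbed by the second, because $t\rho^{-d}\le C\varepsilon^\delta\zeta^\beta$. By (2.1) and (4.4),
$$f(E[w_2])\ge e^{-2\psi}\big(1-\alpha+c\zeta^\beta\rho^{-2}\big)\ge1+(c\rho^{-2}-C)\zeta^\beta .$$
For $\rho\le\rho_*$, with $\rho_*$ small, this is at least $1+\zeta^\beta\ge1+c\varepsilon^\beta$. ∎

Define the lower barrier
$$\underline\phi=\max\{-\omega,-\psi\}\ \text{ on }\mathcal B,\qquad\underline\phi=-\psi\ \text{ on }M\setminus\mathcal B.$$
By (4.1), (4.4) and $\nu>\beta$, for any fixed $\rho_0>0$ and small $\varepsilon$,
$$\psi<\omega\ \text{ on }\{\rho\le\rho_1\},\qquad\omega<\psi\ \text{ on }\{\rho\ge\rho_0\}. \tag{4.5}$$
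So $\underline\phi$ is continuous, and each branch is used only where Lemma 4.2 applies to it.

**Lemma 4.3.** *For small $\varepsilon$ and every admissible $w=w_p+\phi$, the maximum of $\phi-\omega$ over $\mathcal B$ is not attained on $\partial\mathcal B$.*

*Proof.* Work in one ball, and let $\Omega=\{\frac14<|x|<\frac12\}$. By (2.2), $\max_{|x|=1}\phi\le\sup_\Omega\phi+C$. On the other hand,
$$\min_{|x|=1}\omega-\sup_\Omega\omega\ge c\,\varepsilon^{d+\delta-\nu}\to\infty.\qquad∎$$

## 5. The degree argument

Attach to each ball one more parameter $z\in[-z_0,z_0]$. In that ball put $\chi=1-\eta(\rho/\rho_1)$, extended by zero. For $w=w_p+\phi$ define, in each ball,
$$\ell=\kappa\big(\Pi(\chi\phi)-t^2z\big)\in\mathcal H.$$
For $\gamma\in[0,1]$ consider the equation
$$\mathcal F[w]=(1-\gamma)\kappa\phi+\gamma\chi\ell\qquad\text{on }M, \tag{5.1}$$
where the last term is summed over the balls. For $\gamma=1$ and $\ell=0$ this is (1.1). For $\gamma=0$ it is uniquely solvable by Lemma 2.1. Its admissible solutions are smooth.

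We call a solution *trapped* if
$$\phi\ge\underline\phi\ \text{ on }M,\qquad\phi\le\omega\ \text{ on }\mathcal B. \tag{5.2}$$

### 5.1. Choice of constants

A trapped solution satisfies $|\phi|\le\omega$ on $\mathcal B$. Since $\rho^{-\nu}$ is integrable, for small $\varepsilon$ we have
$$\sup|\ell|\le C_1Kt, \tag{5.3}$$
with $C_1$ independent of $K$. Fix $\rho_0\le\rho_*$ such that $c_0\rho_0^{-2}-\kappa>C_1$.

The operators
$$\mathcal L_\gamma=\Delta+n-(1-\gamma)\kappa-\gamma\kappa\Pi$$
are diagonal in spherical harmonics, and all their eigenvalues are at most $-n$. By the resulting $L^2$ bound and interior estimates, $|\mathcal L_\gamma^{-1}T_p|\le C_2$ on $\{\rho\ge\rho_0\}$, uniformly in $\gamma$ and $p$.

Fix $K>\max\{K_0,C_2,1\}$. From now on constants may depend on $K$.

### 5.2. Trapped solutions

**Lemma 5.1.** *For small $\varepsilon$, trapped solutions satisfy*
$$|\phi|_2\le Ct\rho^{-\nu-2}\qquad\text{on }\{\rho\ge\rho_1\}. \tag{5.4}$$
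*Along any sequence of trapped solutions with $\varepsilon\to0$ and convergent parameters, $\phi/t\to-\mathcal L_\gamma^{-1}T_p$ in $C^2_{\rm loc}(\mathbb R^n)$ in each ball. Here $\gamma,p$ are the limiting parameters. If $\gamma=1$, the limit is $\varphi_p$.*

*Proof.* For a symmetric matrix $Y$ let
$$G(Y)=\sup\{a:\ Y-aI\in\Gamma,\ f(Y-aI)\ge1\}.$$
This function is finite, Lipschitz and nondecreasing on all symmetric matrices. It is smooth near $\frac12I$, and its differential at $\frac12I$ is $\frac1n\operatorname{tr}$. Equation (5.1) says
$$G\Big(e^{-\frac2n[(1-\gamma)\kappa\phi+\gamma\chi\ell]}\,E[w_p+\phi]\Big)=0,$$
where we now treat $\ell$ as a given function.

Take a point at which $\rho=r\ge\rho_1$, and a small fixed $b>0$. The $g_p$-ball of radius $br$ about this point lies in $\mathcal B$, and $\rho$ is comparable to $r$ on it. Rescale normal coordinates so that it becomes $B_1$, and write $\phi=(br)^2u$. The equation becomes $F[u]=0$, with $F$ nondecreasing in $D^2u$. Put $\sigma=tr^{-\nu-2}$, which tends to zero uniformly by (4.1). By (3.2), (5.2) and (5.3):

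- $F$ is uniformly elliptic and uniformly smooth in a fixed neighborhood of the zero jet;
- its linearization at $0$ is $\frac1n\Delta_0$, up to coefficients of size $O(b)+o(1)$ in $C^3$;
- $\|F[0]\|_{C^3(B_1)}+\|u\|_{L^\infty(B_1)}\le C\sigma$.

For small $b$, the inverse function theorem gives a solution $u_0$ of $F[u_0]=0$ with zero boundary values and $\|u_0\|_{C^{4,1/2}}\le C\sigma$. Apply Savin's theorem to the operator $F[u_0+\cdot\,]$ and the function $u-u_0$. It shows that $u$ is bounded in $C^{2,1/2}(B_{1/2})$, with jets in the neighborhood above.

Now $F[u]-F[0]=-F[0]$ is a linear uniformly elliptic equation for $u$ with uniformly Hölder coefficients. Schauder estimates give $\|u\|_{C^{2,1/2}(B_{1/4})}\le C\sigma$. This proves (5.4), and it shows that $\phi/t$ is precompact in $C^2_{\rm loc}$.

By (3.3) and dominated convergence, any limit $\varphi$ satisfies $\mathcal L_\gamma\varphi=-T_p$ away from $\infty$, and $|\varphi|\le K\rho^{-\nu}$. Since $\nu<n-2$, the equation holds across $\infty$ in the sense of distributions. This identifies $\varphi$.

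For $\gamma=1$, applying $\Pi$ gives $n\Pi_0\varphi=\kappa\Pi\varphi$. So $\Pi\varphi=0$ and $\varphi=\varphi_p$. ∎

**Lemma 5.2.** *For small $\varepsilon$, every trapped solution satisfies (5.2) strictly. Moreover, the solution for $\gamma=0$ is trapped.*

*Proof.* On $\{\rho\ge\rho_0\}$, Lemma 5.1 gives $|\phi|\le(C_2+o(1))t<\omega$. Also $\underline\phi=-\omega$ there, by (4.5). So equality in (5.2) can occur only outside this set. There are three cases.

- Suppose $\phi=\omega$ at a point. The point is interior to $\mathcal B$ by Lemma 4.3. Comparison and Lemma 4.2(a) give $\mathcal F[w]<-C_1Kt$ there. But $\phi>0$ at the point, so (5.1) and (5.3) give $\mathcal F[w]\ge-C_1Kt$.
- Suppose $\phi=\underline\phi=-\omega$ at a point. Then $\rho>\rho_1$ there, by (4.5). Comparison and Lemma 4.2(b) give $\mathcal F[w]>C_1Kt$. But $\phi<0$ at the point, so (5.1) gives $\mathcal F[w]\le C_1Kt$.
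- Suppose $\phi=\underline\phi=-\psi$ at a point. Comparison and Lemma 4.2(c) give $c\varepsilon^\beta\le\mathcal F[w]\le C_1Kt$, contrary to (4.1).

This proves the first claim.

Now let $\mathcal F[w]=\kappa\phi$. Suppose that $a=\max_{\mathcal B}(\phi-\omega)\ge0$. The maximum is interior by Lemma 4.3. At a maximum point,
$$\kappa(\omega+a)=\mathcal F[w]\le\mathcal F[w_p+\omega]+na<\kappa\omega+na,$$
which is impossible because $\kappa>n$.

Suppose next that $a=\max_M(\underline\phi-\phi)\ge0$. At a maximum point let $\phi_*\in\{-\omega,-\psi\}$ be a branch that equals $\underline\phi$. By Lemma 4.2 and (4.5), $\mathcal F[w_p+\phi_*]>\kappa\phi_*$ there. Hence
$$\kappa(\phi_*-a)=\mathcal F[w]\ge\mathcal F[w_p+\phi_*]-na>\kappa\phi_*-na,$$
which is again impossible. ∎

For each ball define
$$\mathcal R_a=-t^{-2}\int\ell Z_a\quad(0\le a\le n),\qquad \mathcal R_*=\big(1-\tfrac1n\big)t^{-2}\,\Pi_0\ell .$$
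These $n+2$ numbers vanish exactly when $\ell=0$.

**Lemma 5.3.** *Uniformly over trapped solutions with $\gamma=1$, as $\varepsilon\to0$,*
$$\mathcal R_a=V_a(p)+o(1),\qquad\mathcal R_*=nz+\Pi_0\mathcal Q(h,\varphi_p)+o(1).$$

*Proof.* It suffices to argue along sequences with convergent parameters. Multiply $\mathcal F[w]=\chi\ell$ by $\chi Z$, where $Z\in\{1,Z_0,\dots,Z_n\}$. Integrate over the sphere and use (3.3).

The derivatives of $\chi$ are supported in $\{\rho_1\le\rho\le2\rho_1\}$. Integration by parts and $\Pi T_p=0$ give
$$\int\chi Z(\Delta+n)\phi=\int\chi\phi\,(\Delta+n)Z+O(t\rho_1^{\,n-2-\nu}),\qquad t\int\chi ZT_p=O(t\rho_1^{\,n-2-d}).$$
Both error terms are $o(t^2)$ by (4.1).

By (5.4), the quadratic and cubic terms of (3.3), divided by $t^2$, are bounded by $C\rho^{-2\nu-4}$ on the support of $\chi$. This function is integrable because $\nu+2<N$. By Lemma 5.1 and dominated convergence, these terms contribute $t^2\int Z\mathcal Q(h,\varphi_p)+o(t^2)$.

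Finally, $\int\chi^2\ell Z=\int\ell Z+o(\|\ell\|)$. Altogether,
$$\ell+o(\|\ell\|)=n\Pi_0(\chi\phi)+t^2\,\Pi\mathcal Q(h,\varphi_p)+o(t^2).$$
By the definition of $\ell$, $n\Pi_0(\chi\phi)=\frac1n\Pi_0\ell+nt^2z$. Hence $\|\ell\|=O(t^2)$, and the lemma follows. ∎

### 5.3. Proof of Proposition 4.1

Fix a small $\varepsilon$. By (5.2) and (2.2), trapped solutions are bounded in $C^0$, uniformly in $\gamma,p,z$. The right side of (5.1) is a smooth function of $(x,w)$, with $\ell$ in a bounded subset of a finite-dimensional space. So the estimates of Section 2 give $\|w\|_{C^3}<R$ for some $R=R(\varepsilon)$.

Let $\mathcal O\subset C^3(M)\times(\mathbb R^{n+1}\times\mathbb R)^L$ be the bounded open set of all $(w,p,z)$ such that

- $\|w\|_{C^3}<R$;
- $p\in\mathcal P$ and $|z|<z_0$ for each ball;
- both inequalities in (5.2) hold strictly.

Equation (5.1) is equivalent to the vanishing of
$$\mathcal W_\gamma(w,p,z)=w-S_g\big(-\kappa w_p-\gamma\kappa\phi+\gamma\chi\ell\big).$$
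Let $\mathcal R$ be the collection of the vectors $(\mathcal R_0,\dots,\mathcal R_n,\mathcal R_*)$ over all balls. Let $\mathcal V$ be the collection of the vectors $(V(p),z)$. By Lemma 2.1, the maps below are compact perturbations of the identity. We claim that
$$\deg\big((\mathcal W_1,\mathcal R),\mathcal O\big)=\deg\big((\mathcal W_1,\mathcal V),\mathcal O\big)=\deg\big((\mathcal W_0,\mathcal V),\mathcal O\big)=\pm1. \tag{5.5}$$

A zero of $\mathcal W_\gamma$ in $\overline{\mathcal O}$ is a trapped solution. By Lemma 5.2 and the choice of $R$, it can lie on $\partial\mathcal O$ only if $p\in\partial\mathcal P$ or $|z|=z_0$ for some ball.

For the first equality, use the linear homotopy from $\mathcal R$ to $\mathcal V$. If $p\in\partial\mathcal P$, the corresponding components equal $V(p)+o(1)\ne0$ by Lemma 5.3. If $|z|=z_0$, then $\mathcal R_*$ has the sign of $z$ by (3.10). So the homotopy has no zero on $\partial\mathcal O$.

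For the second equality, use the homotopy $(\mathcal W_\gamma,\mathcal V)$. Its zeros have $p=p_0$ and $z=0$ in every ball, so they do not lie on $\partial\mathcal O$.

Finally, $\mathcal W_0=w-S_g(-\kappa w_p)$. So $(\mathcal W_0,\mathcal V)$ has exactly one zero, and this zero lies in $\mathcal O$ by Lemma 5.2. Its local degree is $\pm1$ by Proposition 3.1. This proves (5.5).

Now replace $S_g$ by $S_{g'}$, keeping $\mathcal O$, $w_p$, $\chi$ and $\Pi$ unchanged. By the continuity and compactness in Lemma 2.1, there are no zeros on $\partial\mathcal O$ for $g'$ in a small convex neighborhood of $g$. So the degree remains $\pm1$. A zero has $\ell=0$ in every ball, and therefore solves (1.1) for $g'$.

It remains to estimate $w$ for $(w,p,z)\in\mathcal O$. At $x=\varepsilon\xi$ we have $w\le\log\varepsilon+C$. Since $\phi\ge-\psi\ge-C$, the volume of $M\setminus\mathcal B$ for $e^{-2w}g$ is $O(\varepsilon^n)$. In each unit ball the volume form is $e^{-n\phi}dV_{g_p}$, with $\phi\ge-C$ and $|\phi|\le Kt\rho^{-\nu}$. Hence
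$$\mathrm{Vol}(e^{-2w}g)=L|\mathbb S^n|+o(1)$$
uniformly on $\mathcal O$. Taking $\varepsilon$ small, and then $g'$ close to $g$, proves assertion 2. ∎

## 6. Proof of Theorem 3

We first arrange that $\bar g$ is conformally flat in a small ball inside the prescribed one. Use normal coordinates at a point, and let $g_S$ be the unit round metric in normal coordinates. For small $a>0$ take a logarithmic cutoff $0\le\eta_a\le1$. It equals $1$ near $0$, is supported in $\{|x|<a\}$, and satisfies $|x||\partial\eta_a|+|x|^2|\partial^2\eta_a|\le a$.

Since $g_S-\bar g=O(|x|^2)$, the metric $\bar g+\eta_a(g_S-\bar g)$ tends to $\bar g$ in $C^1$ as $a\to0$. In $\{|x|<a\}$ its Schouten tensor is
$$(1-\eta_a)A_{\bar g}(0)+\tfrac12\eta_aI+O(a).$$
By convexity of $\Gamma$, this metric is admissible for small $a$. We skip this step if $\bar g$ is already conformally flat in the prescribed ball.

We may thus write $\bar g=e^{-2\hat w}g_0$, with $g_0$ flat on a small ball $U$. Choose disjoint open balls $U_1,U_2,\dots$ in $U$. Choose a sequence $L_j$ that takes every positive integer value infinitely often. Fix a complete metric on the Fréchet space of smooth symmetric 2-tensors. Let $\mathcal N_0$ be a closed neighborhood of $g_0$, as small as we wish, such that $e^{-2\hat w}g$ is an admissible metric for all $g\in\mathcal N_0$.

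Suppose that $g_{j-1}$ lies in the interior of $\mathcal N_{j-1}$ and is flat on $U_i$ for all $i\ge j$. Apply Proposition 4.1 in $U_j$ with $L=L_j$. It gives a metric $g_j$ in the interior of $\mathcal N_{j-1}$, equal to $g_{j-1}$ outside $U_j$. Choose a closed neighborhood $\mathcal N_j\subset\mathcal N_{j-1}$ of $g_j$, of diameter less than $2^{-j}$, on which assertion 2 holds.

The $g_j$ converge to a smooth metric $g_\infty\in\bigcap_j\mathcal N_j$. It equals $g_1$ on $U_1$, so it is not locally conformally flat. For each $j$ it has a solution with $\min w<-j$ and volume within $1/j$ of $L_j|\mathbb S^n|$. The metric $g=e^{-2\hat w}g_\infty$ has all the required properties. ∎

## 7. Proof of Theorems 1 and 2

It remains to exhibit polynomials with $P(q)<0$. The formulas below come from substitution in (1.3). Put
$$\pi_j=\frac{N+1}{(N-4)(N-5)\cdots(N-j)},$$
which is positive in every case used.

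**Case $d=4$.** Take $q=15-8s$. Then $(b_j)=(38N-14,\ 48-24N)$ and
$$P_1=-2\pi_5(7N^2+177N-9124),$$
$$P_2=-12\pi_6(N-33)(N-1)(7N^2+363N-382).$$
So $P_1<0$ and $P_2\le0$ for $n\ge66$.

**Case $d=6$.** Take $q=70-49s+8s^2$. Then $(b_j)=(189N-42,\ 246-163N,\ 32N-96)$. With $u=N-18$,
$$P_1=-4\pi_7\,(58u^4+3715u^3+50419u^2+401172u+887040),$$
$$P_2=-24\pi_8\,u\,(58u^5+5289u^4+154236u^3+2037155u^2+15230070u+68544000).$$
So $P_1<0$ and $P_2\le0$ for $n\ge36$.

**Case $d=8$.** Take $q=106-79s+17s^2-s^3$. Then $(b_j)=(291N-54,\ 372-271N,\ 71N-192,\ 20-5N)$. With $u=N-15$,
$$\begin{aligned}P_1=-2\pi_9\,(&215u^6+14063u^5+238221u^4+2449225u^3\\&+13134100u^2+39054312u+45083304),\\
P_2=-12\pi_{10}\,(&215u^8+18213u^7+503017u^6+6969777u^5+61509480u^4\\&+352008002u^3+994647688u^2+2032822488u+100578240).\end{aligned}$$
So $P_1<0$ and $P_2<0$ for $n\ge30$.

Since $\theta\ge0$, these three cases and Theorem 3 prove Theorem 2. For Theorem 1 we need one more polynomial.

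**Case $d=10$, $n=27$.** Take $q=5200-3900s+860s^2-60s^3+s^4$. Then $(b_j)=(190450,\,-162930,\,39270,\,-2924,\,51)$, and the rational numbers (1.3) satisfy
$$-7.480\cdot10^6<P_1<-7.479\cdot10^6,\qquad 6.43\cdot10^8<P_2<6.44\cdot10^8.$$

For $\sigma_k$ we have $\theta=2(k-1)/(n-2)^2$. In each column of the next table, $P_1<0<P_2$. So $P<0$ exactly when
$$k-1<k_*:=-\frac{(n-2)^2P_1}{2P_2}.$$

| $d$ | 4 | 4 | 4 | 6 | 8 | 8 | 10 |
|---|---|---|---|---|---|---|---|
| $n$ | 65 | 64 | 63 | 35 | 29 | 28 | 27 |
| $k_*$ exceeds | 118 | 54 | 32 | 19 | 11 | 3.09 | 3.6 |
| used for $k\le$ | 28 | 27 | 27 | 11 | 6 | 4 | 3 |

For $k\ge2$, the condition $2d<\min\{n-4,n_\Gamma\}$ reads $n>2k+2d$. Theorem 3 therefore applies in each of the following ranges:

- $n\ge\max\{63,\ 2k+9\}$;
- $n\ge\max\{35,\ 2k+13\}$;
- $n\ge\max\{29,\ 2k+17\}$;
- $n=28$ and $k\le4$;
- $n=27$ and $k\le3$.

Together these cover all $n\ge n(k)$. This proves Theorem 1. ∎
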